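\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\EM}{\mathcal{E}^{\{\mathbf M\}}}
\newcommand{\hm}{h_{\mathbf m}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

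\title[Boundary branch points of least area discs]
{Boundary branch points of least area discs and almost analytic reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a least area disc spanning a Jordan curve of class $C^{1,\alpha}$ in $\R^3$ has no boundary
branch points, and so is immersed up to the boundary.
In higher codimension such points do occur on smooth curves, and we determine how much regularity excludes them.
For curves in a regular Denjoy--Carleman class they are absent in every codimension if and only if
$\sum_k (M_{k-1}/M_k)^{1/2}=\infty$. This holds for the quasianalytic classes, and for the Gevrey class of order $s$
precisely when $s\le 2$.
The tools are a reflection principle based on almost analytic extensions and a Liouville theorem for the
change of energy caused by moving the branch point into the interior.
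\end{abstract}

\keywords{Plateau problem, boundary branch points, almost analytic extensions, Denjoy--Carleman classes, reflection principle}
\subjclass[2020]{26E10, 30D60, 49Q05, 53A10}

\maketitle

\tableofcontents

\section{Introduction}

The solution of Plateau's problem by Douglas \cite{Douglas} and Rad\'o \cite{Rado} spans a Jordan curve
$\Gamma\subseteq\R^n$ by a conformal harmonic map of the disc which has least area.
The construction does not rule out branch points, i.e., zeros of the differential.
For $n=3$ there are none in the interior, by the work of Osserman \cite{Osserman}, Alt \cite{Alt}, and
Gulliver \cite{Gulliver73}.
Whether they can lie on the boundary is a classical problem; see \cite{White,DHT,Tromba}.
Gulliver and Lesley \cite{GL} excluded them for real analytic curves in $\R^3$, and White \cite{White} did so for real
analytic curves in any codimension. To our knowledge, the problem has remained open for smooth curves in $\R^3$, and
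no class of curves larger than the analytic one was known to work in every codimension.

In this article we solve the problem in $\R^3$, and we find the exact regularity threshold in higher codimension.
For the latter we use the description of ultradifferentiable functions by almost analytic extensions, which is due to
Dynkin \cite{Dynkin} and was developed further by F\"urd\"os, Nenning, Rainer, and Schindl \cite{FNRS}.

\subsection{Curves in three-space}

Let $\D$ be the open unit disc and $\Gamma\subseteq\R^n$ a rectifiable Jordan curve.
Let $\cC(\Gamma)$ be the set of maps $Y\in C^0(\ol\D,\R^n)\cap W^{1,2}(\D,\R^n)$ whose boundary values are a
monotone parametrization of $\Gamma$. By a \emph{least area disc} spanning $\Gamma$ we mean a minimizer $F$ of
\[
  E(Y):=\frac12\int_\D|\nabla Y|^2
\]
in $\cC(\Gamma)$. It is classical that these are exactly the conformally parametrized minimizers of area, that they are
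harmonic, and that they map $\p\D$ homeomorphically onto $\Gamma$.
If $\Gamma$ is a regular curve of class $C^{1,\alpha}$, $0<\alpha<1$, then $F\in C^{1,\alpha}(\ol\D)$, and if
$\Gamma$ is smooth, then $F\in C^\infty(\ol\D)$; see \cite{Hildebrandt,Kinderlehrer,Nitsche} and \cite{DHT}.
A \emph{boundary branch point} is a point $p\in\p\D$ with $dF(p)=0$.

\begin{theorem}\label{thm:R3}
Let $\Gamma\subseteq\R^3$ be a regular Jordan curve of class $C^{1,\alpha}$, where $0<\alpha<1$.
Then no least area disc spanning $\Gamma$ has a boundary branch point.
\end{theorem}

In view of the interior regularity recalled above, every such disc is an immersion of $\ol\D$.

For smooth curves, certain types of boundary branch points were excluded by Wienholtz \cite{Wienholtz} and
Tromba \cite{Tromba} by means of higher variations. The obstacle is that the sheets of the surface may have contact of
infinite order. Gulliver \cite{Gulliver91} constructed a minimal surface with smooth boundary and a boundary branch
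point from which no curve of self-intersection emanates, so that Osserman's argument does not apply to it.
Theorem \ref{thm:R3} shows that such surfaces never have least area.
The boundary regularity theorem of Hardt and Simon \cite{HS} concerns minimizers among all oriented surfaces and
does not cover minimizers among discs.

\subsection{Ultradifferentiable curves in any codimension}

Theorem \ref{thm:R3} is false in $\R^4=\C^2$, since holomorphic curves minimize area; the standard example is
$z\mapsto(z^3,\exp(-z^{-1/2}))$, $\Re z\ge0$, cf.\ \cite{White}.
So the threshold lies between the smooth and the real analytic category.

Let $\mathbf M=(M_k)$ be a positive sequence and $m_k:=M_k/k!$. We call $\mathbf M$ \emph{regular} if
$1=m_0\le m_1$, the sequence $\mathbf m=(m_k)$ is logarithmically convex, $m_k^{1/k}\to\infty$, and
$(M_{k+1}/M_k)^{1/k}$ is bounded.
The \emph{Denjoy--Carleman class} $\EM$ consists of the smooth functions which satisfy $|f^{(k)}|\le C^{k+1}M_k$ for all $k$
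on compact sets. It is stable under differentiation and composition.
A curve is \emph{of class $\EM$} if it locally has regular parametrizations in this class.

\begin{theorem}\label{thm:DC}
Let $\mathbf M$ be regular. The following are equivalent.
\begin{enumerate}
\item We have
\begin{equation}\label{eq:K}
   \sum_{k\ge1}\Big(\frac{M_{k-1}}{M_k}\Big)^{1/2}=\infty.
\end{equation}
\item For every $n$, no least area disc spanning a Jordan curve of class $\EM$ in $\R^n$ has a boundary branch point.
\item The same holds for $n=4$.
\end{enumerate}
\end{theorem}

Quasianalyticity means $\sum_k M_{k-1}/M_k=\infty$ and hence implies \eqref{eq:K}.
The Gevrey class of order $s>1$ corresponds to $M_k=k!^s$.

\begin{corollary}
Least area discs spanning Jordan curves of a regular quasianalytic class, or of Gevrey order $s\le2$, have no
boundary branch points. For every $s>2$ there is a Jordan curve of Gevrey order $s$ in $\R^4$ which bounds a least
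area disc with a boundary branch point.
\end{corollary}

\subsection{Methods}

Near a boundary branch point two sheets of the surface overlap above approximately a half-plane.
Their difference is the real part of a holomorphic map $G$, and in Section \ref{sec:branch} both problems are reduced
to showing that $G=0$.

In Section \ref{sec:move} we reconnect the sheets along a slit. This is Osserman's operation, but we do not require the
sheets to meet along the slit. We compute the change of energy as a function of the tip of the slit.
In codimension one this function solves an elliptic equation in the limit of small scales, and a maximum principle shows that it
takes negative values. This gives Theorem \ref{thm:R3}.

In higher codimension this argument excludes contact of finite order, thanks to an observation of White \cite{White}.
Contact of infinite order is treated in Section \ref{sec:reflection}. We run Lewy's reflection \cite{Lewy} with an
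almost analytic extension of $\Gamma$ in place of its complexification. As in \cite{Dynkin,FNRS}, the bound for $\db$
survives compositions, inversions, and the solution of differential equations. At the end it is converted into
$\EM$-estimates for $G$, to which the uniqueness theorem of Salinas and Korenblum applies.
The examples which show that \eqref{eq:K} is necessary are constructed in Section \ref{sec:example}.

Throughout, $a\cdot b:=\sum_j a_jb_j$ is the bilinear product on $\C^n$, $d(z,A)$ is the distance of $z$ to a set $A$,
and $C$ denotes constants which may change from line to line.

\section{Boundary branch points}\label{sec:branch}

In this section $F$ is a least area disc spanning a regular $C^{1,\alpha}$ Jordan curve $\Gamma\subseteq\R^n$.
We write $F=\Re X$, where $X:\ol\D\to\C^n$ is holomorphic in $\D$ and of class $C^{1,\alpha}$. Then
$X'=F_x-iF_y$, and conformality means $X'\cdot X'=0$.

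\subsection{The normal form}

Fix $p\in\p\D$. By a M\"obius transformation we identify a neighborhood of $p$ in $\ol\D$ with a half-disc
$\{|z|<r,\ \Im z\ge0\}$, where $p$ corresponds to $0$. We assume $X(0)=0$.
The next lemma is well known for smoother curves, cf.\ \cite{DHT}; we include a proof for $C^{1,\alpha}$.

\begin{lemma}\label{lem:normal}
After an orthogonal transformation of $\R^n$ and a dilation of $z$,
\begin{equation}\label{eq:normal}
  X'(z)=Qz^{Q-1}\big(\mathbf a+O(|z|^{\alpha/2})\big),\qquad \mathbf a:=(1,-i,0,\ldots,0),
\end{equation}
where $Q\ge1$ is an odd integer.
\end{lemma}

\begin{proof}
Let $\tau(x)$ be the oriented unit tangent of $\Gamma$ at $F(x)$ and let $R(x):=2\tau\tau^T-I$. This matrix function is
of class $C^{0,\alpha}$. On the real axis $F_x=|F_x|\tau$ and $F_y\perp\tau$, whence $\ol{X'}=RX'$.
Put $Y(z):=X'(z)$ for $\Im z>0$ and $Y(z):=R(0)\ol{X'(\ol z)}$ for $\Im z<0$.
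The boundary values of $Y$ from below and above satisfy $Y_-=JY_+$ with $J:=R(0)R$, and $J(0)=I$.

Let $\chi$ be a test function equal to $1$ near $0$ and let $J_\delta:=I+\chi(x/\delta)(J-I)$.
The $C^{0,\alpha/2}$-norm of $J_\delta-I$ is $O(\delta^{\alpha/2})$.
By the Plemelj--Privalov theorem, the Cauchy integral $K\nu$ of a $C^{0,\alpha/2}$-density $\nu$ supported in
$[-1,1]$ is of class $C^{0,\alpha/2}$ on both closed half-planes, with the corresponding norm estimate, and
$(K\nu)_+-(K\nu)_-=\nu$.
So for small $\delta$ the equation $\nu=(I-J_\delta)(I+(K\nu)_+)$ has a small solution.
Then $T:=I+K\nu$ is invertible and $T_-=J_\delta T_+$.

Consequently $T^{-1}Y$ has no jump near $0$, and so it is holomorphic there. It does not vanish identically. Thus
$X'(z)=z^{Q-1}(a+O(|z|^{\alpha/2}))$ for some integer $Q\ge1$ and some $a\ne0$.
Since $a\cdot a=0$, the vectors $\Re a$ and $\Im a$ are orthogonal and of equal length, which gives
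\eqref{eq:normal}. Finally, $F_x=|F_x|\tau$ shows that $x^{Q-1}$ does not change sign.
\end{proof}

In particular, there are only finitely many boundary branch points. They are the points with $Q\ge3$.

\subsection{The difference of two sheets}\label{sec:sheets}

Let $p$ be a boundary branch point. We set
\[
  w:=\tfrac12(X_1+iX_2)=z^Q(1+o(1)),\qquad \zeta:=w^{1/Q}=z(1+o(1)),\qquad \sigma:=e^{2\pi i/Q}.
\]
By \eqref{eq:normal}, $d\zeta/dz\to1$ as $z\to0$. So $\zeta$ is a conformal coordinate near $p$, of class $C^1$ up to the
boundary, and we regard $X$ as a function of $\zeta$. Its domain $\Omega$ is given near $0$ by
\[
  \theta_-(|\zeta|)<\arg\zeta<\theta_+(|\zeta|),
\]
where $\theta_\pm$ are continuous, $\theta_-\to0$, and $\theta_+\to\pi$ at $0$.

Let $\varepsilon:=\alpha/(2Q)$. Fix $\theta>0$ and $\beta$ such that
\begin{equation}\label{eq:beta}
  1<\beta<\beta_0:=(1+\varepsilon)(1-2\theta/\pi),
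\end{equation}
and consider the sectors $S_r:=\{0<|w|<r,\ \theta<\arg w<\pi-\theta\}$.
Since $Q\ge3$, both $w^{1/Q}$ and $\sigma w^{1/Q}$ lie in $\Omega$ if $w\in\ol{S_r}\setminus\{0\}$ and $r$ is small.
So there are two disjoint \emph{sheets} $S^1_r,S^2_r\subseteq\D$ above $S_r$, and we put
\[
  X^1(w):=X(w^{1/Q}),\qquad X^2(w):=X(\sigma w^{1/Q}),\qquad G:=X^2-X^1.
\]

\begin{lemma}\label{lem:G}
On $S_r$ we have $G=O(|w|^{1+\varepsilon})$, $G'=O(|w|^\varepsilon)$, and
\begin{equation}\label{eq:tangential}
  |G_1'|+|G_2'|\le C|w|^\varepsilon|G'|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:normal}, $(X^j)'=\mathbf a+O(|w|^\varepsilon)$ for $j=1,2$, which gives the first two assertions.
Both $(X^j)'$ are null vectors, so $G'\cdot((X^1)'+(X^2)')=0$. Hence $|G_1'-iG_2'|\le C|w|^\varepsilon|G'|$.
Moreover, $G_1+iG_2=0$ by the definition of $w$.
\end{proof}

\subsection{False branch points}

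\begin{definition}
The boundary branch point $p$ is called \emph{false} if $G$ vanishes identically.
\end{definition}

In that case $X(\sigma\zeta)=X(\zeta)$ on the connected set $\theta_-\le\arg\zeta\le\theta_+-2\pi/Q$. Therefore every
boundary point $q\ne p$ near $p$ satisfies $X(q)\in X(\D)$.
False branch points are excluded by a continuation argument in the spirit of \cite{GOR,GL}.

\begin{proposition}\label{prop:false}
If all boundary branch points of $F$ are false, then there are none.
\end{proposition}

\begin{proof}
Let $P$ be the finite set of boundary branch points, and let $Z$ be the interior in $\p\D$ of the set
$\{q\in\p\D:X(q)\in X(\D)\}$. By the preceding observation, $Z\cup P$ is open in $\p\D$.

We claim that it is closed. Let $q\in\ol Z\setminus P$. Then $X$ is injective on a neighborhood $N$ of $q$ in $\ol\D$,
and it is also injective on $\p\D$. Hence the fiber of $X$ through $q$ consists of $q$ and finitely many points
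$z_1,\ldots,z_l\in\D$. Choose discs $N_j\Subset\D$ around $z_j$ with $X(q)\notin X(\p N_j)$, and a ball $U\subseteq\C^n$ around $X(q)$
so small that it misses all $X(\p N_j)$ and that $X^{-1}(U)\subseteq N\cup\bigcup_jN_j$.
By the proper mapping theorem, $A:=U\cap\bigcup_jX(N_j)$ is an analytic subset of $U$. After shrinking $U$, it is
the zero set of finitely many holomorphic functions $f_k$.

If $q'\in Z$ is close to $q$, then $X(q')$ has a preimage in $\D$. This preimage is not in $N$, and so $X(q')\in A$.
Thus the functions $f_k\circ X$ vanish on a boundary arc, and hence on a neighborhood of $q$ in $\ol\D$.
This neighborhood is mapped into $A\subseteq X(\D)$. So $q\in Z$, and the claim is proved.

If $P\neq\emptyset$, it follows that $Z\cup P=\p\D$. Now let $q$ be a point at which the non-constant subharmonic
function $|F|^2$ is maximal. Then $q\in\p\D$ and $F(q)\notin F(\D)$, so $q\notin Z$.
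By Hopf's lemma $dF(q)\ne0$, so $q\notin P$. This is a contradiction.
\end{proof}

\section{Moving the branch point into the interior}\label{sec:move}

In this section $\eta=x+iy$ is the variable in the upper half-plane $\HH$.
For $\beta>1$ let $\cH_\beta$ be the space of holomorphic functions $H:\HH\to\C$ such that $y^\beta|H|$ is bounded.

\subsection{A Liouville theorem}

Let $H\in\cH_\beta$ and $g:=\Re H$. We define
\begin{align}
  V(x,y)&:=\int_0^\infty g(x,y\cosh s)\,ds=\int_y^\infty\frac{g(x,t)}{\sqrt{t^2-y^2}}\,dt,\label{eq:V}\\
  W_g(x,y)&:=\int_y^\infty t\,\big(V_y^2-V_x^2\big)(x,t)\,dt.\label{eq:W}
\end{align}
By the Cauchy estimates, the derivatives of order $k$ of $g$ are $O(y^{-\beta-k})$. The same is then true for $V$.
Hence $W_g$ is smooth and
\begin{equation}\label{eq:Wdecay}
  |W_g|\le Cy^{-2\beta}.
\end{equation}

\begin{lemma}\label{lem:VW}
We have
\begin{gather}
  y\int_y^\infty\frac{V_y(x,t)}{\sqrt{t^2-y^2}}\,dt=-\frac\pi2\,g(x,y),\label{eq:Abel}\\
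  |\nabla W_g|=y|\nabla V|^2,\qquad \Delta W_g=|\nabla V|^2.\label{eq:Weyl}
\end{gather}
\end{lemma}

\begin{proof}
The identity \eqref{eq:Abel} is Abel's inversion formula. It follows from Fubini's theorem and
\[
  V_y(x,t)=\int_t^\infty\frac{u\,g_y(x,u)}{t\sqrt{u^2-t^2}}\,du,\qquad
  \int_y^u\frac{dt}{t\sqrt{t^2-y^2}\sqrt{u^2-t^2}}=\frac{\pi}{2yu}.
\]
Since $g$ is harmonic,
\begin{equation}\label{eq:axial}
  V_{xx}+V_{yy}+\frac{V_y}y=\int_0^\infty\frac{d}{ds}\Big(\frac{\sinh s}{y}\,g_y(x,y\cosh s)\Big)ds=0.
\end{equation}
Thus $y\,\p_x(V_y^2-V_x^2)=2\,\p_y(yV_xV_y)$, and \eqref{eq:W} yields
\[
  \p_xW_g=-2yV_xV_y,\qquad \p_yW_g=y(V_x^2-V_y^2).
\]
This gives the first identity in \eqref{eq:Weyl}. Furthermore,
$\Delta W_g=V_x^2-V_y^2-2yV_y\Delta V=|\nabla V|^2$, by \eqref{eq:axial}.
\end{proof}

Up to sign, $V$ and $W_g$ are related in the same way as the two potentials of Weyl's static axially symmetric metrics \cite{Weyl}.

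\begin{proposition}\label{prop:Liouville}
Let $\beta>1$, $H\in\cH_\beta$, and $g=\Re H$. If $W_g\ge0$ on $\HH$, then $H=0$.
\end{proposition}

\begin{proof}
Write $W=W_g$. Let $\Delta_h=y^2\Delta$ and $|\nabla\cdot|_h=y|\nabla\cdot|$ refer to the hyperbolic metric.
By \eqref{eq:Weyl},
\begin{equation}\label{eq:PDE}
  \Delta_hW=|\nabla W|_h.
\end{equation}
This may be read as a linear elliptic equation with a locally bounded first order coefficient. By the strong maximum
principle, either $W=0$ or $W>0$ everywhere. In the first case $\nabla V=0$ by \eqref{eq:Weyl}, so $g=0$ by
\eqref{eq:Abel}. Then $H$ is constant and therefore zero.

Suppose that $W>0$. Let $\rho$ be the hyperbolic distance to $i$, let $2<\lambda<2\beta$, and put $f:=e^{-\lambda\rho}$.
There is $\rho_0>0$ such that
\[
  \Delta_hf-|\nabla f|_h=\lambda(\lambda-\coth\rho-1)f>0\qquad\text{for }\rho\ge\rho_0.
\]
Choose $c>0$ with $W\ge cf$ on the circle $\rho=\rho_0$. If $W-cf$ took a negative value in $\rho>\rho_0$, it would
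attain a negative minimum there, because $W>0$ and $f\to0$ as $\rho\to\infty$. At the minimum
\[
  \Delta_hW\ge c\,\Delta_hf>c|\nabla f|_h=|\nabla W|_h,
\]
contrary to \eqref{eq:PDE}. Hence $W(0,y)\ge cy^{-\lambda}$ for large $y$. This contradicts \eqref{eq:Wdecay}.
\end{proof}

\begin{remark}
The assumption $\beta>1$ is sharp. For $H=i/\eta$ one finds $V=\pi/(2|\eta|)$ and $W_g=\pi^2y^2/(8|\eta|^4)>0$.
\end{remark}

\subsection{Comparison functions}

For $b\in\HH$ let $\ell_b:=\{b+it:t\ge0\}$. The next lemma identifies $W_g(b)$ as a change of energy.
The formulas in its proof come from the classical treatment of mixed boundary value problems by Hankel transforms;
cf.\ \cite{Sneddon}.

\begin{lemma}\label{lem:u}
Let $H\in\cH_\beta$ be continuous on $\ol\HH\cup\{\infty\}$ with finite Dirichlet integral, let $g=\Re H$, and let $b\in\HH$.
There is a function $u\in W^{1,2}_{\mathrm{loc}}(\HH\setminus\ell_b)$, continuous up to $\R\cup\{\infty\}$ and up to
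both sides of $\ell_b$, such that:
\begin{enumerate}
\item $u=g$ on $\R\cup\{\infty\}$.
\item The values of $u$ on the two sides of $\ell_b$ satisfy $u_++u_-=0$.
\item $\displaystyle\int_{\HH\setminus\ell_b}|\nabla u|^2=\int_\HH|\nabla g|^2+\frac4\pi W_g(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $b=iy_0$. Set
\[
  f_1(t):=\tfrac2\pi V_y(0,t),\qquad f_0(t):=\tfrac2\pi V_x(0,t)\qquad\text{for }t\ge y_0,
\]
and $f_0=f_1=0$ for $t<y_0$. Both functions are $O(t^{-\beta-1})$. On the quadrant $x>0$, $y>0$ define
\[
  \varphi_j(x,y):=\int_0^\infty\widehat f_j(k)\,e^{-kx}\sin(ky)\,dk,\qquad
  \widehat f_j(k):=\int_0^\infty f_j(t)J_j(kt)\,t\,dt,\qquad j=0,1,
\]
where $J_0,J_1$ are the Bessel functions. Plancherel's theorem for the sine, cosine, and Hankel transforms gives
\begin{equation}\label{eq:Plancherel}
  \int_{x,y>0}|\nabla\varphi_j|^2=\frac\pi2\int_0^\infty k\widehat f_j(k)^2\,dk=\frac\pi2\int_{y_0}^\infty tf_j(t)^2\,dt.
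\end{equation}
Let $s=x-iy$. By the formulas for the Laplace transforms of $J_0$ and $J_1$,
\[
  \varphi_0=\Im\int_{y_0}^\infty\frac{tf_0(t)}{\sqrt{s^2+t^2}}\,dt,\qquad
  \varphi_1=\Im\int_{y_0}^\infty\Big(1-\frac{s}{\sqrt{s^2+t^2}}\Big)f_1(t)\,dt,
\]
with the principal branch of the root. Since $|s^2+t^2|\ge|t^2-|s|^2|$, these functions are continuous on the closed
quadrant and tend to $0$ at infinity. They vanish for $y=0$. Letting $x\to0$ we obtain
\begin{equation}\label{eq:trace0}
  \varphi_0(0,y)=\int_0^y\frac{tf_0(t)}{\sqrt{y^2-t^2}}\,dt,
\end{equation}
which vanishes for $y\le y_0$. In the same way, by \eqref{eq:Abel},
\[
  \varphi_1(0,y)=y\int_y^\infty\frac{f_1(t)}{\sqrt{t^2-y^2}}\,dt=-g(0,y)\qquad\text{for }y\ge y_0.
\]
Hence $u:=g+u_1+u_0$, where $u_1:=\varphi_1(|x|,y)$ and $u_0:=\sgn(x)\varphi_0(|x|,y)$, has the asserted regularity
and satisfies (1) and (2).

It remains to compute the energy. By parity, $\int\nabla u_0\cdot\nabla u_1=0$. Green's formula in the two quadrants,
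followed by \eqref{eq:trace0} and \eqref{eq:V}, gives $\int\nabla g\cdot\nabla u_1=0$ and
\[
  \int\nabla g\cdot\nabla u_0=-2\int_{y_0}^\infty g_x(0,y)\varphi_0(0,y)\,dy=-2\int_{y_0}^\infty tf_0(t)V_x(0,t)\,dt.
\]
To justify Green's formula, replace $\varphi_j$ by $\sgn(\varphi_j)\max\{|\varphi_j|-\delta,0\}$, which has compact support in
$\{x\ge0,\ y>0\}$, and let $\delta\to0$. Together with \eqref{eq:Plancherel} we get
\[
  \int|\nabla u|^2-\int|\nabla g|^2
  =\int_{y_0}^\infty t\Big(\frac4\pi V_y^2+\frac4\pi V_x^2-\frac8\pi V_x^2\Big)(0,t)\,dt=\frac4\pi W_g(b).\qedhere
\]
\end{proof}

\subsection{Comparison surfaces}

We return to the setting of Section \ref{sec:sheets}.
Let $\Phi:\HH\to S_r$ be a conformal map with $\Phi(\infty)=0$. It extends to a homeomorphism of the closures, and
$|\Phi(\eta)|\le C|\eta|^{-(1-2\theta/\pi)}$. By Lemma \ref{lem:G} and \eqref{eq:beta},
\begin{equation}\label{eq:Hdecay}
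  |G(\Phi(\eta))|\le C(1+|\eta|)^{-\beta_0},
\end{equation}
and the components of $G\circ\Phi$ satisfy the assumptions of Lemma \ref{lem:u}.

\begin{lemma}\label{lem:surgery}
Let $g_j:=\Re(G_j\circ\Phi)$. Then $\sum_{j=1}^nW_{g_j}\ge0$ on $\HH$.
\end{lemma}

\begin{proof}
Fix $b\in\HH$. The arc $\Phi(\ell_b)$ lifts to arcs $\ell^1\subseteq S^1_r$ and $\ell^2\subseteq S^2_r$, both ending at $p$.
Cut $\ol\D$ along them. The result is a closed disc whose boundary consists of the circle $\p\D$, opened at $p$, and of
four consecutive banks $\ell^1_+,\ell^1_-,\ell^2_+,\ell^2_-$.
Glue $\ell^1_-$ to $\ell^2_+$ and then $\ell^1_+$ to $\ell^2_-$, identifying points with the same value of $w$.
Each time we fold together two adjacent boundary arcs. So we obtain a closed topological disc $\Sigma$ whose boundary is
the original circle $\p\D$.

The conformal structure of $\D$ extends to $\Sigma$. Along the seams $w$ is a chart, and at their common tip
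$(w-\Phi(b))^{1/2}$ is one. The part of $\D$ between $\ell^1$ and $\ell^2$ closes up at $p$ to an interior point, at which
$w$ is a chart. The two remaining parts near $p$ join to the region
\[
  Q\theta_-\le\arg w\le Q\theta_+-2\pi,
\]
which $w^{1/(Q-2)}$ maps homeomorphically onto a one-sided neighborhood of a point on a Jordan arc.
By Carath\'eodory's theorem this yields a boundary chart.
So $\Sigma$ is a compact bordered Riemann surface, and it is conformally equivalent to $\ol\D$.

Apply Lemma \ref{lem:u} to each $g_j$ and transport the resulting $\R^n$-valued function $u$ to $S_r$ by $\Phi$.
Let $F^0:=\frac12\Re(X^1+X^2)$, so that $F$ equals $F^0-\frac12\Re G$ on $S^1_r$ and $F^0+\frac12\Re G$ on $S^2_r$. Define
\[
  Y:=F^0-\tfrac12u\ \text{ on }S^1_r,\qquad Y:=F^0+\tfrac12u\ \text{ on }S^2_r,\qquad Y:=F\ \text{ elsewhere}.
\]
By Lemma \ref{lem:u}(1) and (2), $Y$ is continuous on $\Sigma$. It has finite energy off finitely many piecewise analytic
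arcs, and so it is of class $W^{1,2}$. Its boundary values are those of $F$.
Thus $Y$ defines an element of $\cC(\Gamma)$. By conformal invariance of the energy and the parallelogram law,
\[
  0\le E(Y)-E(F)=\frac14\int_{S_r}\big(|\nabla u|^2-|\nabla\Re G|^2\big)=\frac1\pi\sum_{j=1}^nW_{g_j}(b).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $p$ be a boundary branch point of a least area disc spanning a regular $C^{1,\alpha}$ Jordan curve in $\R^n$.
Suppose that there is a unit vector $v\in\R^n$ such that $G^\perp:=G-(G\cdot v)v$ satisfies
\begin{equation}\label{eq:line}
  |(G^\perp)'|\le\delta_r|G'|\quad\text{on }S_r,\qquad\text{where }\delta_r\to0\text{ as }r\to0.
\end{equation}
Then $p$ is false.
\end{proposition}

\begin{proof}
Suppose that $G\ne0$. Let $r$ be small and let $\Phi:\HH\to S_r$ be as above.
By \eqref{eq:Hdecay} and $\beta<\beta_0$, the function $y^\beta|G\circ\Phi|$ attains a positive maximum in $\HH$.
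Composing $\Phi$ with a map $\eta\mapsto c_1\eta+c_2$, where $c_1>0$ and $c_2\in\R$, we may assume that it does so at $i$.
Then $H^r:=(G\circ\Phi)/|G(\Phi(i))|$ satisfies
\[
  |H^r|\le y^{-\beta},\qquad |H^r(i)|=1,\qquad |(H^r)'|\le Cy^{-\beta-1},
\]
with $C$ independent of $r$. Along a sequence $r\to0$ the maps $H^r$ converge locally uniformly to a non-zero map with
components in $\cH_\beta$. By \eqref{eq:line}, its part orthogonal to $v$ is constant and hence zero.
So the limit is $Hv$ for some $H\in\cH_\beta\setminus\{0\}$.

Since $W_g$ is quadratic in $g$, Lemma \ref{lem:surgery} gives $\sum_jW_{\Re H^r_j}\ge0$.
By dominated convergence in \eqref{eq:V} and \eqref{eq:W}, we obtain $W_{\Re H}=\sum_jW_{v_j\Re H}\ge0$.
This contradicts Proposition \ref{prop:Liouville}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R3}]
For $n=3$ the estimate \eqref{eq:tangential} implies \eqref{eq:line} with $v=(0,0,1)$.
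So all boundary branch points are false, and Proposition \ref{prop:false} applies.
\end{proof}

\section{Ultradifferentiable boundary curves}\label{sec:reflection}

Let $\mathbf M$ be regular and set $\hm(t):=\inf_{k\in\N}m_kt^k$. This function is increasing and vanishes to infinite order at $0$.
Since $m_{k+1}\le C^{k+1}m_k$,
\begin{equation}\label{eq:h}
  \hm(t)\le Ct\,\hm(Ct).
\end{equation}
We need two known results. The first is Dynkin's extension theorem \cite{Dynkin}; see \cite[Theorem 1.2]{FNRS}.

\begin{theorem}\label{thm:Dynkin}
Let $f$ be of class $\EM$ near $0\in\R$. There is a $C^1$-function $\wt f$ on a neighborhood of $0$ in $\C$ which agrees with
$f$ at the real points and satisfies $|\db\wt f(t)|\le C\hm(C|\Im t|)$.
\end{theorem}

The second is the uniqueness theorem of Salinas \cite{Salinas} and Korenblum \cite{Korenblum}.

\begin{theorem}\label{thm:Korenblum}
Let $B\subseteq\C$ be an open disc with $0\in\p B$. Condition \eqref{eq:K} holds if and only if the zero function is the
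only holomorphic function $g$ on $B$ which satisfies $\sup_B|g^{(k)}|\le C^{k+1}M_k$ for some $C$ and all $k$, and whose derivatives of
all orders $k\ge0$ tend to zero at $0$.
\end{theorem}

In the rest of this section $\Gamma\subseteq\R^n$ is a Jordan curve of class $\EM$, $F$ is a least area disc spanning it,
and $p$ is a boundary branch point. We keep the notation of Section \ref{sec:sheets}.
Let $\gamma$ be a regular $\EM$-parametrization of $\Gamma$ near $\gamma(0)=0$. By \eqref{eq:normal},
$\gamma'(0)$ is a multiple of the first unit vector.

\subsection{Almost analytic reflection}

The factor $|\zeta|^{Q-1}$ in the following estimate is essential. It says that the rate of vanishing is governed by
distances on the surface, which near $p$ are much smaller than distances in the parameter domain.

\begin{proposition}\label{prop:reflection}
As a function of $\zeta$, the map $X$ has a $C^1$-extension $\wt X$ to a neighborhood of $0$ in $\C$ such that
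\begin{equation}\label{eq:reflection}
  |\db\wt X(\zeta)|\le C\hm\big(C|\zeta|^{Q-1}d(\zeta,\Omega)\big).
\end{equation}
\end{proposition}

\begin{proof}
We first work in the coordinate $z=x+iy$. Extend $\gamma$ and $\gamma'$ by Theorem \ref{thm:Dynkin}, and put
$\Theta:=\wt{\gamma'}/(\wt{\gamma'}\cdot\wt{\gamma'})$. Then $|\db\Theta(t)|\le C\hm(C|\Im t|)$ near $0$.
On a small closed upper half-disc we define $t=t(z)$ by the ordinary differential equation
\begin{equation}\label{eq:ODE}
  t_y=i\,\Theta(t)\cdot X'(x+iy),\qquad t(x,0)=\gamma^{-1}(F(x)).
\end{equation}
Then $t$ is of class $C^1$ and has a continuous mixed derivative $t_{xy}$. Since $t$ is real for $y=0$, \eqref{eq:normal} gives
\begin{equation}\label{eq:Imt}
  |\Im t(z)|\le C|z|^{Q-1}y.
\end{equation}
Consider $e:=2\db t=t_x-\Theta(t)\cdot X'$. On the real axis $F_x=\gamma'(t)t_x$ and $F_y\cdot\gamma'(t)=0$, so $e=0$ there.
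Since $X'$ is holomorphic, \eqref{eq:ODE} implies
\[
  e_y=2i\,\db(\Theta\circ t)\cdot X'=i\big(e\,\p\Theta(t)+2\,\ol{\p t}\;\db\Theta(t)\big)\cdot X'.
\]
By \eqref{eq:Imt} and Gronwall's inequality, $|e|\le C\hm(C|z|^{Q-1}y)$.
By the chain rule, the same bound holds for $\db(\wt\gamma\circ t)$.

Now set $\wt X:=X$ for $y\ge0$ and
\[
  \wt X(\ol z):=\ol{2\wt\gamma(t(z))-X(z)}\qquad\text{for }y\ge0.
\]
The two definitions agree on the real axis, where $\wt\gamma\circ t=\Re X$. Since $\db\wt X$ vanishes there from both sides,
$\wt X$ is of class $C^1$. We have
\begin{equation}\label{eq:dbz}
  |\db\wt X(z)|\le C\hm(C|z|^{Q-1}y^-),\qquad y^-:=\max\{-y,0\}.
\end{equation}
From $\p t=\Theta(t)\cdot X'+e/2$ and \eqref{eq:normal} we get
$\p(2\wt\gamma\circ t-X)=Qz^{Q-1}(\ol{\mathbf a}+o(1))$. Therefore
$\p\wt X=Qz^{Q-1}(\mathbf a+o(1))$ on a full neighborhood of $0$.

It follows that $\wt w:=\frac12(\wt X_1+i\wt X_2)=z^Q(1+o(1))$. Its root $\wt\zeta=z(1+o(1))$ extends $\zeta$ and satisfies
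$d\wt\zeta=d\wt w/(Q\wt\zeta^{Q-1})$. Thus $\p\wt\zeta\to1$ as $z\to0$, and, by \eqref{eq:h}, $\db\wt\zeta$ obeys a bound of the
form \eqref{eq:dbz}. So $\wt\zeta$ is a $C^1$-diffeomorphism near $0$, and $y^-$ is comparable to $d(\wt\zeta,\Omega)$.
The chain rule shows that $\wt X\circ\wt\zeta^{-1}$ satisfies \eqref{eq:reflection}.
\end{proof}

\subsection{Contact of finite order}

Since $\Gamma$ is smooth, $X$ and $\zeta$ are smooth up to the boundary. So $X$ has a Taylor expansion
\begin{equation}\label{eq:Taylor}
  X\sim\sum_{k\ge Q}a_k\zeta^k,\qquad a_Q=\mathbf a,
\end{equation}
which may be differentiated term by term. The following lemma is in essence due to White \cite{White}.
It uses only the smoothness of $\Gamma$.

\begin{lemma}\label{lem:finite}
We have $a_k=0$ whenever $Q$ does not divide $k$.
\end{lemma}

\begin{proof}
Otherwise let $d$ be the least index with $a_d\neq0$ and $Q\nmid d$. Then
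\begin{equation}\label{eq:leading}
  G'(w)=\tfrac dQ(\sigma^d-1)\,w^{d/Q-1}(a_d+o(1)).
\end{equation}
By \eqref{eq:tangential}, the first two components of $a_d$ vanish; write $a_d=(0,0,a'')$.
The sum $\sum_{k<d}a_k\zeta^k$ is a polynomial in $w$. Its real part parametrizes a smooth surface $\xi''=f(\xi')$ in
$\R^2\times\R^{n-2}$ with $df(0)=0$. For $\varrho(\xi):=\xi''-f(\xi')$ we obtain
\[
  \varrho(F)=\Re(a''\zeta^d)+O(|\zeta|^{d+1}).
\]
On the boundary we have $\zeta=x+O(x^2)$ and $F(x)=\gamma(t(x))$, where $t(x)=cx^Q+O(x^{Q+1})$ with $c\ne0$. Hence
\[
  (\varrho\circ\gamma)(t(x))=\Re(a'')\,x^d+O(x^{d+1}).
\]
Since $\varrho\circ\gamma$ is smooth, the order of vanishing of the left-hand side is infinite or a multiple of $Q$.
So $\Re a''=0$, and $a_d$ is a complex multiple of a real unit vector $v$.
Now \eqref{eq:leading} implies \eqref{eq:line}, and Proposition \ref{prop:criterion} gives $G=0$.
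This contradicts \eqref{eq:leading}.
\end{proof}

\subsection{Contact of infinite order}

\begin{proposition}\label{prop:infinite}
There is an open disc $B$ with $0\in\p B$ to which $G$ extends holomorphically, such that
$\sup_B|G^{(k)}|\le C^{k+1}M_k$ for all $k$ and all derivatives of $G$ tend to zero at $0$.
\end{proposition}

\begin{proof}
Let $\wt G(\zeta):=\wt X(\sigma\zeta)-\wt X(\zeta)$. By \eqref{eq:reflection}, $|\db\wt G|\le C\hm(C|\zeta|^Q)$ on a disc
around $0$. In the Cauchy--Pompeiu formula for $\wt G$ on this disc we insert
\[
  \frac1{\xi-\zeta}=\sum_{j<N}\frac{\zeta^j}{\xi^{j+1}}+\frac{\zeta^N}{\xi^N(\xi-\zeta)},\qquad N=Qk,
\]
and use $\hm(C|\xi|^Q)\le C^km_k|\xi|^N$. We find that on a smaller disc, independent of $k$, the map $\wt G$ differs from a
polynomial of degree less than $N$ by at most $C^{k+1}m_k|\zeta|^N$.
By Lemma \ref{lem:finite}, $\wt G$ vanishes to infinite order at $0$ in a sector, so this polynomial is zero.
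Taking the infimum over $k$ gives
\begin{equation}\label{eq:flat}
  |\wt G(\zeta)|\le C\hm(C|\zeta|^Q).
\end{equation}

Lemma \ref{lem:finite} also shows that $F=(\Re w,\Im w,0,\ldots,0)+O(|w|^2)$. On $\Gamma$ the second coordinate is bounded by
a multiple of the square of the first. Hence $Q\theta_-=O(|w|)$ and $Q\theta_+=Q\pi+O(|w|)$.
The points of $B:=\{|w-i\rho|<\rho\}$ satisfy $\sin(\arg w)>|w|/(2\rho)$. So, if $\rho$ is small, both
$B^{1/Q}$ and $\sigma B^{1/Q}$ are contained in $\Omega$.

We now regard $\wt G$ as a function of $w=\zeta^Q$ for $-\pi/4\le\arg w\le5\pi/4$. On $B$ it is the holomorphic continuation of $G$.
For such $w$ and for $w'\in B$ with root $\zeta'\in B^{1/Q}$ we have
\[
  |w-w'|=\prod_{j=0}^{Q-1}|\zeta'-\sigma^j\zeta|\ge c\,|\zeta|^{Q-1}|\zeta'-\zeta|,
\]
because the angle between $\zeta'$ and $\sigma^j\zeta$ is at least $3\pi/(4Q)$ for $1\le j\le Q-1$.
Thus \eqref{eq:reflection} gives $|\p_{\ol w}\wt G|\le C\hm(Cd(w,B))$; the factor $|\zeta|^{1-Q}$ from the change of variable
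is absorbed by \eqref{eq:h}.

Multiply $\wt G$ by a cut-off function of $\arg w$, which equals $1$ on $[-\pi/8,9\pi/8]$ and is supported in $(-\pi/4,5\pi/4)$,
and by a cut-off function of $|w|$, which equals $1$ near $\ol B$.
Where the first one is not locally constant, its gradient is $O(1/|w|)$ and $|w|\le Cd(w,B)$.
Where the second one is not locally constant, $d(w,B)$ is bounded from below.
By \eqref{eq:flat} and \eqref{eq:h}, we obtain a continuous extension $\widehat G$ of $G|_B$ with compact support, of class $C^1$
off the origin, such that
\[
  |\db\widehat G(w)|\le C\hm(Cd(w,B)).
\]
We differentiate the Cauchy--Pompeiu formula, as in \cite{Dynkin,FNRS}. For $w\in B$ this gives
\[
  |G^{(k)}(w)|\le\frac{k!}\pi\int_{\operatorname{supp}\widehat G}\frac{C^{k+1}m_k\,d(\xi,B)^k}{|\xi-w|^{k+1}}\,d\mathcal L^2(\xi)
  \le C^{k+1}M_k.
\]
In particular, $G$ is smooth on $\ol B$. By \eqref{eq:flat}, its Taylor series at $0$ vanishes.
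\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$ in Theorem \ref{thm:DC}]
By Proposition \ref{prop:infinite} and Theorem \ref{thm:Korenblum}, every boundary branch point is false.
By Proposition \ref{prop:false}, there are none.
\end{proof}

\section{Branched discs beyond the threshold}\label{sec:example}

The implication $(2)\Rightarrow(3)$ in Theorem \ref{thm:DC} is trivial. It remains to construct an example in $\R^4$
when \eqref{eq:K} fails. We prescribe the difference of the two sheets by means of a Cauchy--Heine integral.

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{thm:DC}]
Suppose that the series in \eqref{eq:K} converges. Then $\EM$ is non-quasianalytic. So it contains a non-decreasing function
$\chi:[0,1]\to[0,1]$ which equals $0$ near $0$ and $1$ near $1$. Put $\vartheta(r):=\chi(r)(\frac\pi2-\sqrt{1-r})$ and
\[
  \Omega_0:=\{re^{i\phi}:0<r<1,\ \vartheta(r)<\phi<\pi-\vartheta(r)\}.
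\]
The boundary of $\Omega_0$ is a Jordan curve of class $\EM$. Near $0$ it is a real segment, and near $i$ it is the analytic
curve $r=1-(\phi-\pi/2)^2$. Exactly one pair of distinct boundary points has the same cube.
It is determined by $\vartheta(r_0)=\pi/6$, and the cube is $ir_0^3$.

By Theorem \ref{thm:Korenblum} and a M\"obius transformation, there is a holomorphic function $g\ne0$ on
$\{|w|<2,\ \Im w>0\}$ which satisfies $|g^{(k)}|\le C^{k+1}M_k$ and is flat at $0$.
Replacing $g(w)$ by $g(\lambda w)$ with a suitable $0<\lambda\le1$, we may assume $g(ir_0^3)\ne0$. Let
\[
  f_0(w):=\frac1{2\pi i}\int_0^{3i/2}\frac{g(s)}{s-w}\,ds,
\]
where we integrate along the imaginary axis. By the Plemelj formula,
\[
  f:=\begin{cases}
     f_0+g&\text{for }0\le\arg w<\pi/2,\\
     f_0&\text{for }\pi/2<\arg w<5\pi/2,\\
     f_0-g&\text{for }5\pi/2<\arg w\le3\pi
  \end{cases}
\]
extends to a function on $\{0<|w|<3/2,\ 0\le\arg w\le3\pi\}$ which is holomorphic in the interior. It satisfies
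$f(e^{2\pi i}w)-f(w)=-g(w)$ for $0<\arg w<\pi$.
Integration by parts and the Plemelj--Privalov theorem show that $f'$ is bounded near $0$.

For real $t$ and imaginary $s$ we have $|s-t|\ge|s|$, and $|g(s)|\le C^{k+2}m_{k+1}|s|^{k+1}$ by Taylor's formula.
Hence $f_0$ is smooth on $\R$ and $|f_0^{(k)}(t)|\le C^{k+1}M_k$. Since $g$ is flat at $0$, the function
$f_0(t)+\sgn(t)g(t)$ is of class $\EM$ near $0$. It gives the values of $f$ on the rays $\arg w=0$ and $\arg w=3\pi$.

Consider the map
\[
  F:\ol{\Omega_0}\to\C^2,\qquad F(z):=(z^3,f(z^3)),\qquad\text{where }\arg z^3:=3\arg z.
\]
It is injective on $\p\Omega_0$, because $g(ir_0^3)\ne0$. So $\Gamma:=F(\p\Omega_0)$ is a Jordan curve.
Near $F(0)$ it is the graph of $f_0+\sgn(t)g$. Elsewhere $F|_{\p\Omega_0}$ is an immersion of class $\EM$, by
stability under composition. Thus $\Gamma$ is of class $\EM$.

Compose $F$ with a Riemann map $\D\to\Omega_0$, which is a diffeomorphism of the closures.
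By Wirtinger's inequality and Stokes' theorem, the energy of every map in $\cC(\Gamma)$ is at least the modulus of the integral
over $\Gamma$ of a primitive of the K\"ahler form. Equality holds for our holomorphic map.
So it is a least area disc, and $dF(0)=0$.
\end{proof}

\end{document}
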